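\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\wt}{\widetilde}
\newcommand{\ii}{\mathbf i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title{The blow-up values of two-dimensional singular Liouville systems}
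\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study $n\times n$ singular Liouville systems
$$-\Delta u_i=\sum_{j=1}^na_{ij}\la_je^{u_j}-2\pi(\alpha_i-2)\delta_0\qquad\text{in }\Om\subset\R^2.$$
When $(a_{ij})$ is a symmetrizable generalized Cartan matrix, of finite, affine or indefinite type, we find all local blow-up masses for all $\alpha_i>0$. They are indexed by the Weyl group. Under the symmetry assumption of Battaglia and Pistoia, each of them is attained by solutions of the Dirichlet problem which exist for all small $\la$. If the boundary values are only required to tend to zero, we replace the symmetry by a necessary and sufficient condition on $\Om$.\\
For $n=2$, this proves the conjecture of Battaglia and Pistoia on blow-up values for matrices with integer entries. For every other matrix in their class we give a counterexample.
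\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{system}
-\Delta u_i=\sum_{j=1}^na_{ij}\la_je^{u_j}-2\pi(\alpha_i-2)\delta_0\quad\text{in }\Om,\qquad i=1,\dots,n,
\end{equation}
often together with the boundary condition
\begin{equation}\label{dir}
u_1=\dots=u_n=0\quad\text{on }\pa\Om.
\end{equation}
Here $\Om\ni0$ is a smooth bounded domain in $\R^2=\CC$, the numbers $\la_i,\alpha_i$ are positive, and $u_i-(\alpha_i-2)\log|x|$ is required to be continuous. The matrix $A=(a_{ij})$ always satisfies
\begin{equation}\label{matrix}
a_{ii}=2,\qquad a_{ij}\le0\ \ (i\ne j),\qquad d_ia_{ij}=d_ja_{ji}\ \text{ for some }d_1,\dots,d_n>0.
\end{equation}
We call $A$ \emph{integral} if its entries are integers, that is, if it is a symmetrizable generalized Cartan matrix. This covers the Toda systems of simple and affine Lie algebras, the sinh-Gordon and Tzitz\'eica equations, and systems of indefinite type. For $n=2$ we write $a_{12}=-a$, $a_{21}=-b$ with $a,b>0$, and take $(d_1,d_2)=(b,a)$.

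Let $\rho_j:=\la_je^{u_j}$. For a sequence of solutions with $A,\alpha$ fixed and $\int_\Om\rho_j\le C$, the \emph{local mass} $m=(m_1,\dots,m_n)$ at the origin is defined along a subsequence by
\begin{equation}\label{mass}
m_j=\lim_{r\to0}\ \lim\int_{B_r}\rho_j .
\end{equation}
We omit the index of the sequence throughout.

For the regular $A_2$ system the local masses were found by Jost, Lin and Wang \cite{jlw}. Singular sources were treated by Lin, Wei, Yang and Zhang \cite{lwyz} in rank two and by Lin, Yang and Zhong \cite{lyz} in types $A,B,C,G_2$. These works allow variable coefficients and give a Weyl group orbit up to integer corrections. Nie \cite{nie2} recently removed the corrections for \eqref{system} in every finite type, using the holomorphic $W$-invariants. Outside finite type, there are results of Jost, Wang, Ye and Zhou \cite{jwyz} for the regular sinh-Gordon equation and of Jevnikar and Yang \cite{jy} for the Tzitz\'eica equation. Cui, Wei, Yang and Zhang \cite{cwyz} and Cui, Nie and Yang \cite{cny} related the masses to the affine Weyl group for the affine types $B_2^{(1)}$, $A$ and $C^t$.

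As for existence, towers of bubbles in symmetric domains were built by Grossi and Pistoia \cite{gp} for the sinh-Gordon equation and by Musso, Pistoia and Wei \cite{mpw} in type $A_n$. Hu and Zhu \cite{hz} obtained particular masses in types $A,B,C,G_2$ on symmetric surfaces. In finite type, Nie \cite{nie1} realized every element of the Weyl group by radial entire solutions. Battaglia and Pistoia \cite{bp} treated all $2\times2$ matrices. They asked which local masses can occur and whether these are attained. We answer both questions for integral matrices of any size.

\begin{definition}\label{word}
To a word $\ii=(i_1,\dots,i_k)$ in the letters $1,\dots,n$ we attach the numbers
\begin{equation}\label{beta}
\beta_\ell=\alpha_{i_\ell}-\sum_{\ell'<\ell}a_{i_\ell i_{\ell'}}\beta_{\ell'},\qquad m_j(\ii)=2\pi\sum_{\ell:\,i_\ell=j}\beta_\ell .
\end{equation}
The word is \emph{admissible} if all $\beta_\ell$ are positive. The set of all $m(\ii)$ with $\ii$ admissible, the empty word included, is denoted by $\mathcal M$.
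\end{definition}

For integral $A$ the admissible words are the reduced words of the Weyl group, and $\mathcal M$ is in bijection with that group (see \cite[Chapter 3]{kac}; the proofs do not use this). For $n=2$ the admissible words alternate, and $\mathcal M\setminus\{0\}$ is the list of \cite{bp}.

Let $G=-\frac1{2\pi}\log|x|+H$ be the Dirichlet Green function with pole $0$. Let $\Phi$ be the holomorphic function near $0$ with $|\Phi|=e^{-2\pi G}$ and $\Phi'(0)>0$; for simply connected $\Om$ it is the Riemann map. Given an admissible word, we put $m=m(\ii)$ and
\begin{equation}\label{u0}
\nu=\frac\alpha2-\frac{Am}{4\pi},\qquad u_j^0=4\pi(1-\nu_j)G.
\end{equation}
A \emph{unit} is a holomorphic function near $0$ which does not vanish at $0$. Powers of $z$ are taken on the universal cover of the punctured disc.

\begin{definition}\label{domain}
The domain $\Om$ is \emph{compatible} with $\ii$, as in \cite{bp}, if it is invariant under the rotation by $2\pi/\mathfrak m$ for some integer $\mathfrak m\ge1$ such that $\beta_\ell/\mathfrak m\notin2\N$ for all $\ell$.

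Next, set $p_j^k=\Phi^{\nu_j-1}$ and perform the following step for $\ell=k,\dots,1$. The function $p^\ell_{i_\ell}$ is $z^{-\beta_\ell/2-1}$ times a unit. If its expansion has no term in $z^{-1}$, let $I_\ell$ be its term-by-term primitive and put
\begin{equation}\label{rec}
p_j^{\ell-1}=p_j^\ell\,I_\ell^{-a_{ji_\ell}},\qquad j=1,\dots,n.
\end{equation}
The domain is \emph{balanced} for $\ii$ if no term in $z^{-1}$ is ever met.
\end{definition}

Being balanced imposes one complex equation on a finite jet of $H$ at $0$ for each $\ell$ with $\beta_\ell\in2\N$. Compatible domains are balanced, because all the units are then series in $z^{\mathfrak m}$. If no $\beta_\ell$ is an even integer, every domain is compatible.

Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be integral, $\alpha_1,\dots,\alpha_n>0$, and let $\ii$ be an admissible word.
\begin{itemize}
\item[(i)] If $\Om$ is compatible with $\ii$, there is $\bar\la>0$ such that \eqref{system}--\eqref{dir} has a solution for every $\la\in(0,\bar\la)^n$, and as $\la\to0$
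\begin{equation}\label{conc}
\rho_j\wk m_j(\ii)\,\delta_0\quad\text{as measures on }\overline\Om,\qquad j=1,\dots,n.
\end{equation}
Moreover $u=u^0+O(|\la|)$ locally uniformly in $\overline\Om\setminus\{0\}$.
\item[(ii)] For any $\Om$, the local mass of any sequence of solutions of \eqref{system} with $\int_\Om(\rho_j+|\nabla u_j|)\le C$ for all $j$ belongs to $\mathcal M$.
\item[(iii)] There is a sequence of solutions of \eqref{system} satisfying \eqref{conc}, with $\la\to0$ and $u\to0$ uniformly on $\pa\Om$, if and only if $\Om$ is balanced for $\ii$. In that case such solutions exist for all small $\la$, with boundary values $O(|\la|)$.
\end{itemize}
\end{theorem}

In (ii), $\la$ need not be small. The gradient bound follows from the mass bound under \eqref{dir}. It also follows, on smaller domains, if the oscillation of $u$ on $\pa\Om$ is bounded.

It is conjectured in \cite{bp} that, for $n=2$, no mass outside $\mathcal M$ occurs when the profile of each component consists of scalar Liouville bubbles. Part (ii) proves this for $a,b\in\N$, with no assumption on the profile. In all other cases the conjecture fails. Up to exchanging the components we may suppose $b\notin\N$.

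\begin{theorem}\label{counter}
Let $n=2$, $a,b>0$, $b\notin\N$, $0<t<\frac12\operatorname{dist}(b,\Z)$, and
$$\alpha_1=2+\frac{2a(1+b)}b\,t,\qquad\alpha_2=2-2t .$$
Then \eqref{system}--\eqref{dir} has a sequence of solutions in the unit disc with $\la\to0$ and local mass
$$m=\big(4\pi,\,4\pi(1+b)\big)\notin\mathcal M .$$
Each component forms exactly one scalar bubble: there are $0<\delta_1\ll\delta_2\ll p\to0$ such that, in $L^1(\R^2)$,
\begin{equation}\label{bubble}
\delta_1^2\rho_1(p+\delta_1\,\cdot)\to U_1,\qquad\delta_2^2\rho_2(p+\delta_2\,\cdot)\to U_{1+b},\qquad\text{where }U_\theta(\xi):=\frac{4\theta^2|\xi|^{2\theta-2}}{(1+|\xi|^{2\theta})^2}.
\end{equation}
\end{theorem}

Thus the list of \cite{bp} is complete for all $\alpha$ and $\Om$ \emph{if and only if} $a$ and $b$ are integers.

\begin{remark}
For integral matrices, part (i) extends the main theorem of \cite{bp} from $n=2$ to every $n$. It also removes the inequality between $\la_1$ and $\la_2$ assumed there for words of maximal length. Part (ii) extends the theorem of \cite{nie2} from finite type to all symmetrizable types, by a proof that does not use $W$-invariants.

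Some questions remain open. For non-integer $a,b$ the existence theorem of \cite{bp} is not superseded, and we do not find the full set of masses. We do not claim that exactly zero boundary values can be achieved on every balanced domain.
\end{remark}

\begin{example}
For the $A_2$ system ($a=b=1$), the mass $2\pi(\alpha_1+\alpha_2,\alpha_1+\alpha_2)$ is obtained in \cite{bp} only when one of $\la_1^{\alpha_1},\la_2^{\alpha_2}$ is much smaller than the other. Part (i) also covers the range where they are comparable. It applies to every domain if none of $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ is an even integer.
\end{example}

\begin{example}
Suppose $\beta_k=2N$ with $N\in\N$, as always happens for integral $A$ when $\alpha=(2,\dots,2)$. The first condition in Definition \ref{domain} is $\operatorname{Res}_0\Phi^{-N-1}=0$. It says that the coefficient of $z^{N+1}$ in the inverse function of $\Phi$ vanishes. This fails for $\Om=\{z+\epsilon z^{N+1}:|z|<1\}$ with small $\epsilon\ne0$. By (iii), the assumption on $\Om$ in (i) cannot be dropped.
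\end{example}

\begin{example}
In the sinh-Gordon case $a=b=\alpha_1=\alpha_2=2$ we have $\beta_\ell=4\ell-2$. Here $\Om$ is balanced for a word of length $k$ if and only if \emph{all derivatives of $H$ of odd order at most $2k-1$ vanish at $0$}. So the central symmetry assumed in \cite{gp} is necessary up to this order.

Indeed, $p^k_{i_k}=\Phi^{-2k}$ and $p_1^\ell p_2^\ell=1$ for all $\ell$. The obstruction at step $\ell$ is the coefficient of $z^{2\ell-1}$ in the unit of $p^\ell_{i_\ell}$. Let $N\le\infty$ be the lowest odd degree in $\Phi/z$. No lower odd degree is ever created, so there is no obstruction if $N>2k-1$. Otherwise, normalize the units to be $1$ at $0$. Each unobstructed step with $2\ell-1>N$ multiplies their coefficients of $z^N$ by $-\frac{2\ell-1+N}{2\ell-1-N}\ne0$, so an obstruction appears at the latest when $2\ell-1=N$. These conditions are analogous to the trivial monodromy conditions of Duistermaat and Gr\"unbaum \cite{dg}.
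\end{example}

The proof of Theorem \ref{main} writes solutions in terms of holomorphic curves in highest weight modules, an idea which goes back to Leznov and Saveliev \cite{ls}. In finite type, Nie \cite{nie1} produced radial blow-up by letting a torus act on such curves. The Wronskian identity we use is the generalized minor identity of Fomin and Zelevinsky \cite{fz}, and its iteration is the reproduction procedure of Mukhin and Varchenko \cite{mv}. The main new point is that this procedure survives blow-up, even when the modules are infinite-dimensional.

In Section \ref{ansatz} we build exact solutions near the origin. Section \ref{proof} proves Theorem \ref{main}, using a proposition on an associated linear system which is established in Section \ref{linear}. Section \ref{nonint} proves Theorem \ref{counter}, with the help of a non-degeneracy result recalled in the Appendix.

\section{The ansatz}\label{ansatz}

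In Sections \ref{ansatz}--\ref{linear} the matrix $A$ is integral. Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\R^n$. For $c\in\R^n$ we set
$$\mu=\frac\alpha2,\qquad\kappa=\min\Big\{\mu_1,\dots,\mu_n,\frac12\Big\},\qquad\nu(c)=\mu-Ac,\qquad R_ic=c+\nu_i(c)\varepsilon_i .$$
Then $\nu_i(R_ic)=-\nu_i(c)$, so $R_i$ is an involution. Given a word, put $c^0=0$ and $c^\ell=R_{i_\ell}c^{\ell-1}$. Formula \eqref{beta} becomes
\begin{equation}\label{cl}
c^\ell=c^{\ell-1}+\frac{\beta_\ell}2\varepsilon_{i_\ell},\qquad m(\ii)=4\pi c^k .
\end{equation}

\subsection{Highest weight modules}

Consider the Kac--Moody algebra of the transpose of $A$, whose generators satisfy
$$[h_i,h_j]=0,\qquad[e_i,f_j]=\delta_{ij}h_i,\qquad[h_j,e_i]=a_{ij}e_i,\qquad[h_j,f_i]=-a_{ij}f_i .$$
We need the following facts \cite[Lemma 10.1, Theorem 11.7]{kac}. The $j$-th fundamental module $V_j$ is generated by a vector $v_j$ with
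$$e_iv_j=0,\qquad h_iv_j=\delta_{ij}v_j,\qquad f_i^{1+\delta_{ij}}v_j=0 .$$
It has a positive definite Hermitian product, linear in the first slot, such that $\|v_j\|=1$, $e_i^*=f_i$ and $h_i^*=h_i$. For each $i$ it is a sum of finite-dimensional representations of the $\mathfrak{sl}_2$ spanned by $e_i,f_i,h_i$.

By a \emph{module} we mean a finite tensor product of $V_j$'s. Give $v_j$ degree $0$ and let $f_i$ raise the degree by $\varepsilon_i$. A module is then the orthogonal sum of finite-dimensional pieces of degree $\gamma\in\Z_{\ge0}^n$. We call $|\gamma|=\sum\gamma_i$ the total degree. For $x$ of total degree $d$,
\begin{equation}\label{growth}
\|h_ix\|+\|e_ix\|+\|f_ix\|\le C(1+d)\|x\|.
\end{equation}
This is clear for $h_i$. If $b_d$ is the norm of $f_i$ in total degree $d$, the identity $\|f_ix\|^2=\|e_ix\|^2+\ip{h_ix}x$ gives $b_d^2\le b_{d-1}^2+C(1+d)$, and \eqref{growth} follows.

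Write $x\wedge y=2^{-1/2}(x\otimes y-y\otimes x)$. For a tuple $x=(x_j)$ with $x_j\in V_j$, write
$$x^{[i]}=\bigotimes_{j\ne i}x_j^{\otimes(-a_{ij})}.$$
The unit vectors $v_i\wedge f_iv_i$ and $v^{[i]}$ are killed by all $e_j$ and have the same $h_j$-eigenvalues $2\delta_{ij}-a_{ij}$. The commutation relations then determine all scalar products in the submodules they generate. Hence there is an isometry $J_i$ between these submodules which sends $v_i\wedge f_iv_i$ to $v^{[i]}$, commutes with the generators, and lowers the degree by $\varepsilon_i$.

An operator $S$, given on all modules or on their completions, is \emph{multiplicative} if it acts factorwise on tensor products, preserves these submodules, and commutes with every $J_i$. In that case
\begin{equation}\label{plucker}
J_i(Sv_i\wedge Sf_iv_i)=(Sv)^{[i]} .
\end{equation}
The elements of the group $SU(2)_i$ obtained from $e_i,f_i,h_i$ are unitary and multiplicative. They fix $v_j$ for $j\ne i$ and act transitively on the unit sphere of $\operatorname{span}(v_i,f_iv_i)$. The element $s_i=\exp\frac\pi2(f_i-e_i)$ sends $v_i$ to $f_iv_i$. It permutes the homogeneous pieces: a piece of degree $\gamma$ on which $h_i=N$ is sent onto the piece of degree $\gamma+N\varepsilon_i$.

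Put $w_\ell=s_{i_1}\cdots s_{i_\ell}$ and let $\gamma_j^\ell$ be the degree of $w_\ell v_j$. For $i=i_\ell$, comparing degrees in \eqref{plucker} with $S=w_{\ell-1}$ gives $\gamma_i^\ell=\gamma_i^{\ell-1}+\varepsilon_i-\sum_ja_{ij}\gamma_j^{\ell-1}$. The other $\gamma_j$ do not change. By induction,
\begin{equation}\label{degree}
\mu\cdot\gamma_j^\ell=c_j^\ell .
\end{equation}

\subsection{Exact solutions near the origin}

Let $X$ be the space of holomorphic functions in the Sobolev space $H^2(B_r)$. It is a Banach algebra, with norm equivalent to $(\sum(1+N)^3r^{2N}|a_N|^2)^{1/2}$ in terms of Taylor coefficients. We treat two cases at once:
\begin{itemize}
\item[(a)] $\Om$ is compatible, and $X_0\subset X$ consists of the series in $z^{\mathfrak m}$;
\item[(b)] $\Om$ is balanced, and $X_0=z^{L+1}X$ for a fixed integer $L\ge\max_\ell\beta_\ell/2$.
\end{itemize}

\begin{proposition}\label{inner}
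For small $r$ there is a $C^1$ map $E$ from a neighbourhood of $0$ in $\R^n\times X_0^n$ to $H^2(B_r\setminus\overline B_{r/2})^n$, with $E(0,\eta)=0$, which has the following property. If $(\la,\eta)$ is in this neighbourhood and all $\la_j>0$, then $u^0+2\re\eta+E(\la,\eta)$ extends to a solution $u$ of \eqref{system} in $B_r$, and
$$\int_{B_r}\rho_j=m_j(\ii)+O(|\la|),\qquad u=u^0+2\re\eta+O(|\la|)\ \text{ locally uniformly in }\overline B_r\setminus\{0\}.$$
In case (a), $E(\la,\eta)$ is invariant under the rotation by $2\pi/\mathfrak m$.
\end{proposition}

\begin{proof}
\emph{Step 1: holomorphic data.}
Run \eqref{rec} starting from $p_j^k=\Phi^{\nu_j-1}e^{\eta_j}$. No term in $z^{-1}$ is met. In case (a) this is because all units are series in $z^{\mathfrak m}$. In case (b) it is because their coefficients of order at most $L$ do not depend on $\eta$. Fix $r$ so small that for $\eta=0$ all the units, including those of the $I_\ell$, are invertible in $X$. Term-by-term integration acts on units as a bounded multiplier of Taylor coefficients. Hence for small $\eta$ the units remain invertible and depend holomorphically on $\eta$.

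Define
$$\phi_j=z^{\mu_j-1}(\Phi/z)^{\nu_j-1}e^{\eta_j},\qquad y_j^k=z^{c_j^k},$$
and obtain the tuple $y^{\ell-1}$ from $y^\ell$ by multiplying the entry $y^\ell_{i_\ell}$ by $I_\ell$. Then $y_j^\ell$ is $z^{c_j^\ell}$ times a unit, and $p_j^\ell=\phi_j\prod_l(y_l^\ell)^{-a_{jl}}$. For $i=i_\ell$, the equation $I_\ell'=p_i^\ell$ reads
\begin{equation}\label{wry}
W(y_i^\ell,y_i^{\ell-1})=\phi_i\prod_{j\ne i}(y_j^\ell)^{-a_{ij}},\qquad\text{where }W(y,\wt y):=y\wt y'-y'\wt y .
\end{equation}

\emph{Step 2: the curves.}
Solve $S'=S\sum_lp_l^0f_l$, $S(0)=1$, degree by degree, and put $F_j=y_j^0Sv_j$. The part of $Sv_j$ of total degree $d$ is
$$\sum_{l_1,\dots,l_d}\bigg(\int_{0<t_1<\dots<t_d<1}\ \prod_{q=1}^dz\,p^0_{l_q}(t_qz)\,dt\bigg)f_{l_1}\cdots f_{l_d}v_j .$$
Recall that $p_l^0$ is $z^{\mu_l-1}$ times a unit. By \eqref{growth} the vectors have norm at most $C^dd!$, while the integral of $\prod t_q^{\kappa-1}$ over the simplex is $\kappa^{-d}/d!$. So the part of $F_j$ of degree $\gamma$ has the form
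\begin{equation}\label{Fbound}
F_{j,\gamma}=z^{\mu\cdot\gamma}\widehat F_{j,\gamma},\qquad\|\widehat F_{j,\gamma}\|_X\le C^{1+|\gamma|},
\end{equation}
where the vector-valued function $\widehat F_{j,\gamma}$ depends holomorphically on $\eta$. By uniqueness for its differential equation, $S$ is multiplicative in each degree. Since $F_i\wedge F_i'=(y_i^0)^2p_i^0\,Sv_i\wedge Sf_iv_i$, formula \eqref{plucker} gives
\begin{equation}\label{curve}
J_i(F_i\wedge F_i')=\phi_iF^{[i]} .
\end{equation}

We claim that
\begin{equation}\label{extremal}
\ip{F_j}{w_\ell v_j}=\pm y_j^\ell .
\end{equation}
This holds for $\ell=0$. Assume it for $\ell-1$. Only $y=\ip{F_i}{w_\ell v_i}$ with $i=i_\ell$ has to be considered. Pair \eqref{curve} with $J_i(w_{\ell-1}v_i\wedge w_\ell v_i)=(w_{\ell-1}v)^{[i]}$. This shows that $W(y_i^{\ell-1},y)$ equals the right side of \eqref{wry} up to sign. Therefore $y=\pm y_i^\ell+Cy_i^{\ell-1}$. By \eqref{degree} and \eqref{Fbound} we have $y=O(|z|^{c_i^\ell})$. As $c_i^\ell>c_i^{\ell-1}$, we get $C=0$.

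\emph{Step 3: the solution.}
Let $w=w_k$ and
$$\wt F_j=\sum_\gamma(\la/4)^{\gamma/2}(w^{-1}F_j)_\gamma,\qquad\tau_j=\|\wt F_j\|^2=\sum_\gamma(\la/4)^\gamma\|(w^{-1}F_j)_\gamma\|^2,$$
in multi-index notation. Each nonzero $(w^{-1}F_j)_\gamma$ equals $w^{-1}F_{j,\gamma'}$ for a single $\gamma'$, and $|\gamma'|\le C(1+|\gamma|)$. By \eqref{Fbound}, the series converge for all small $\la$. The function $\tau_j$ is single-valued, and its series converges both in $C(\overline B_r)$ and in $H^2(B_r\setminus\overline B_{r/2})$. That series makes sense for $\la$ in a full neighbourhood of $0$, and it is $C^1$ in $(\la,\eta)$ by Cauchy's estimates. By \eqref{extremal}, its term with $\gamma=0$ is $|z|^{2c_j^k}$.

If all $\la_j>0$, then $\tau_j>0$ on $\overline B_r$, because $F_{j,0}=y_j^0v_j$ has no zeros. Since $w$ is multiplicative and $J_i$ lowers the degree by $\varepsilon_i$, the curves $\wt F_j$ satisfy \eqref{curve} with $(\la_i/4)^{1/2}\phi_i$ in place of $\phi_i$. Hence
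$$\Delta\log\tau_i=\frac{4\|\wt F_i\wedge\wt F_i'\|^2}{\tau_i^2}=\la_i|\phi_i|^2\prod_j\tau_j^{-a_{ij}} .$$
No Dirac mass appears at $0$, since $\log\tau_i$ is continuous. Thus $u_i=\log|\phi_i|^2-\sum_ja_{ij}\log\tau_j$ solves \eqref{system}, with $\rho_i=\Delta\log\tau_i$. All the assertions follow, with $E_i=-\sum_ja_{ij}\log(\tau_j|z|^{-2c_j^k})$ and the masses computed by the divergence theorem.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Existence}

We prove (i) and the sufficiency in (iii), which correspond to cases (a) and (b). Inside $B_r$ we use Proposition \ref{inner}. Outside we seek $u=u^0+\psi$ with $\psi\in H^2(\Om\setminus\overline B_r)^n$ such that
\begin{equation}\label{match}
\begin{cases}
-\Delta\psi_i=\sum_ja_{ij}\la_je^{u_j^0+\psi_j}&\text{in }\Om\setminus\overline B_r,\\
\psi\text{ and }2\re\eta+E(\la,\eta)\text{ have the same Cauchy data}&\text{on }\pa B_r,\\
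\psi=P&\text{on }\pa\Om .
\end{cases}
\end{equation}
In case (a) we set $P=0$, require $\eta(0)$ to be real, and work with functions invariant under the rotation. In case (b) the components of $P$ are unknown harmonic polynomials of degree at most $L$.

At $\la=0$ the problem is linear in $(\eta,\psi,P)$. As $(\eta,P)$ varies, $2\re\eta-P$ runs exactly once through the harmonic functions in $H^2(B_r)^n$ (the invariant ones in case (a)). So, in the unknowns $2\re\eta-P$ inside and $\psi-P$ outside, the linear operator is that of the Dirichlet problem for $\Delta$ in $\Om$ with prescribed jumps of the Cauchy data on $\pa B_r$. It is an isomorphism onto the space of data, whose components lie in
$$L^2(\Om\setminus B_r)\times H^{3/2}(\pa B_r)\times H^{1/2}(\pa B_r)\times H^{3/2}(\pa\Om).$$
The implicit function theorem solves \eqref{match} for all small $\la$, with $(\eta,\psi,P)=O(|\la|)$. The glued function solves \eqref{system} and equals $P$ on $\pa\Om$. Its asymptotics, including \eqref{conc}, follow from Proposition \ref{inner}.\qed

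\subsection{The local masses}

Define
$$\Sigma=\bigcup_{\gamma\in\Z^n_{\ge0}}\{\sigma\in\mu\cdot\gamma+\Z:\ \sigma\ge\kappa|\gamma|\}\subset[0,\infty).$$
This set depends only on $\alpha$, and it has $O(N^{n+1})$ points in $[0,N]$. Let $\cD_r$ be the space of series $\sum_{\sigma\in\Sigma}a_\sigma z^\sigma$ which converge absolutely for $|z|<r$, and let $\cD=\bigcup_{r>0}\cD_r$. The \emph{order} of a nonzero series is its smallest exponent.

The next proposition is proved in Section \ref{linear}.

\begin{proposition}\label{key}
On a fixed disc $B_R$ consider a sequence of continuous functions $\tau_j>0$ and holomorphic functions $g_j$ such that
\begin{equation}\label{tau}
\Delta\log\tau_i=4|\phi_i|^2\prod_j\tau_j^{-a_{ij}},\qquad\phi_i=z^{\mu_i-1}e^{g_i}.
\end{equation}
Assume that $\log\tau_j\to2c_j\log|z|$ in $L^1_{\rm loc}$ and that $g_j-g_j(0)\to g_j^\infty$ locally uniformly. Put $\phi_j^\infty=z^{\mu_j-1}e^{g_j^\infty}$.

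Then there is a set $\mathcal Y\subset(\cD\setminus\{0\})^n$, containing $(z^{c_1},\dots,z^{c_n})$, with the following property. For each $Y\in\mathcal Y$ and each $i$, every solution $\wt Y$, for small $|z|$, of
\begin{equation}\label{wr}
W(Y_i,\wt Y)=\phi_i^\infty\prod_{j\ne i}Y_j^{-a_{ij}}
\end{equation}
belongs to $\cD$, and replacing $Y_i$ by $\wt Y$ gives another element of $\mathcal Y$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Put $c=m/4\pi$. Fix $B_R\Subset\Om$ and set
\begin{equation}\label{pot}
\log\tau_j(x)=\frac1{2\pi}\int_{B_R}\log|x-x'|\,\rho_j(x')\,dx' .
\end{equation}
The function
\begin{equation}\label{harm}
u_i+\log(\la_i/4)+\sum_ja_{ij}\log\tau_j-2(\mu_i-1)\log|x|
\end{equation}
is harmonic in $B_R$, and its gradient is bounded in $L^1$. Writing it as $2\re g_i$, we obtain \eqref{tau} with $g_i'$ locally bounded.

Now replace $\rho_j$ by $r^2\rho_j(r\,\cdot)$, where $r\to0$ along the sequence so slowly that the new densities converge to $m_j\delta_0$ against $C_c(\CC)$. Rescale $\tau_j$ and $g_j$ accordingly. Then $g_j'\to0$ locally uniformly. Also $\nabla\log\tau_j\to2c_jx/|x|^2$ in $L^1_{\rm loc}$, because the total masses are bounded and the kernel $x/|x|^2$ vanishes at infinity. After multiplying the $\tau_j$ by constants and adding suitable constants to the $g_j$, Proposition \ref{key} applies in $B_1$.

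We also need the Pohozaev identity
\begin{equation}\label{Q}
Q(c):=\sum_id_ic_i\big(\mu_i+\nu_i(c)\big)=0,
\end{equation}
which follows from the usual symmetrization. Let $\xi$ be a smooth compactly supported vector field equal to $x$ near $0$. Multiply
$$\nabla\log\rho_i=2(\mu_i-1)\frac x{|x|^2}-\frac1{2\pi}\sum_ja_{ij}\int\frac{x-x'}{|x-x'|^2}\rho_j(x')\,dx'+o(1)$$
by $d_i\rho_i\xi$, integrate, and sum over $i$. By \eqref{matrix}, the kernel in the double integral may be replaced by $\frac{(x-x')\cdot(\xi(x)-\xi(x'))}{2|x-x'|^2}$. This is bounded, equals $\frac12$ near $(0,0)$, and tends to $0$ at infinity. In the limit,
$$-2\sum_id_im_i=2\sum_id_i(\mu_i-1)m_i-\frac1{4\pi}\sum_{i,j}d_ia_{ij}m_im_j,$$
which is \eqref{Q}. Note that $Q(c+t\varepsilon_i)=Q(c)+2d_it(\nu_i(c)-t)$ for all $c$ and $t$, so $Q\circ R_i=Q$.

Let $\mathcal C\subset\Sigma^n$ be the set of order vectors of the elements of $\mathcal Y$. It contains $c$. It is also invariant under each $R_i$. To see this, let $Y\in\mathcal Y$ have order vector $c'$, and choose the solution $\wt Y$ of \eqref{wr} with no term in $z^{c_i'}$. Its order $\wt c$ differs from $c_i'$. Comparing lowest terms gives $c_i'+\wt c=\mu_i-\sum_{j\ne i}a_{ij}c_j'$, that is, $\wt c=c_i'+\nu_i(c')$.

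Starting from $c$, apply some $R_i$ with $\nu_i<0$ as long as this is possible. Each step strictly decreases one coordinate. Since $\Sigma\subset[0,\infty)$ is locally finite, we stop after finitely many steps, at a vector $c'\ge0$ with $\nu(c')\ge0$. Then $Q(c')=0$ forces $c'=0$. By \eqref{cl}, the steps read backwards form an admissible word $\ii'$ with $m=m(\ii')$.
\end{proof}

\subsection{The condition on the domain}

It remains to prove the necessity in (iii). By Green's representation, $u\to u^0$ in $L^1(\Om)$. Define $\tau_j,g_j$ by \eqref{pot} and \eqref{harm} on a small disc, this time without rescaling. Then $\log\tau_j\to2c_j^k\log|z|$ in $L^1$. By \eqref{harm}, Proposition \ref{key} applies with $\phi_j^\infty$ a constant multiple of $z^{\mu_j-1}(\Phi/z)^{\nu_j-1}$.

Suppose that the procedure of Definition \ref{domain} has reached stage $\ell$, and that there is $Y\in\mathcal Y$ such that, for all $j$,
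$$Y_j=z^{c_j^\ell}\cdot\text{unit},\qquad p_j^\ell=\text{const}\cdot\phi_j^\infty\prod_lY_l^{-a_{jl}} .$$
This is true for $\ell=k$. For $i=i_\ell$, equation \eqref{wr} says that $\wt Y/Y_i$ is a primitive of a nonzero multiple of $p_i^\ell$. A term in $z^{-1}$ would produce a logarithm, and $\wt Y$ would be unbounded as $\arg z\to\infty$ with $|z|$ small and fixed. This is impossible for $\wt Y\in\cD$. So $I_\ell$ is defined, and a multiple of $Y_iI_\ell$ solves \eqref{wr}. Substituting it for $Y_i$ gives the same situation at stage $\ell-1$. Hence $\Om$ is balanced.\qed

\section{Linear theory}\label{linear}

We prove Proposition \ref{key} in five steps. The first three concern a single solution of \eqref{tau}, and their constants may depend on it. Results of the type of Step 1 are known, see Suto \cite{suto}; we include the short argument.

\medskip\noindent\emph{Step 1: unitary propagators.}
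On a module $V$, let $D$ be multiplication by $1+d$ in total degree $d$. Let $V^s$ be the completion for the norm $\|D^sx\|$, and $V^\infty=\bigcap_sV^s$. Let $\Pi_d$ be the projection onto total degree at most $d$.

Let $M(t)$ be a skew-symmetric linear combination of the $e_j,f_j,h_j$, with continuous coefficients of size $|M(t)|$. For $x\in V^\infty$, solve the finite-dimensional problems $\psi_d'=\Pi_dM\psi_d$, $\psi_d(t_0)=\Pi_dx$. As $M$ changes the total degree by at most one, \eqref{growth} gives
$$\Big|\frac d{dt}\|D^s\psi_d\|^2\Big|=\big|\ip{[D^{2s},M]\psi_d}{\psi_d}\big|\le C_s|M(t)|\,\|D^s\psi_d\|^2 .$$
The embeddings $V^{s+1}\subset V^s$ are compact. So a subsequence converges to a solution of $\psi'=M\psi$ in $V^\infty$, with
$$\|D^s\psi(t)\|\le e^{C_s\int|M|}\|D^sx\|.$$
Solutions conserve $\|\psi\|$ and are therefore unique. The solution operators extend to unitary operators on $V^0$.

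These operators are multiplicative. Indeed, the approximations preserve graded submodules, and tensor products of solutions and their images under $J_i$ are again solutions. If $|M|$ is integrable at $-\infty$, the bounds above show that the operators and their inverses converge strongly as $t_0\to-\infty$, so we may take $t_0=-\infty$. Let $K$ be the group generated by all these operators. It contains every $SU(2)_i$.

\medskip\noindent\emph{Step 2: there are holomorphic curves $F_j$ in $V_j^0$ with $\|F_j\|^2=\tau_j$ which satisfy \eqref{curve}.}
On the universal cover of $B_R\setminus\{0\}$ put
$$q_j=\phi_j\prod_l\tau_l^{-a_{jl}/2},\qquad P=\sum_j\Big(\frac12(\pa\log\tau_j)h_j+q_jf_j\Big),\qquad\mathcal X=P\,dz-P^*d\bar z .$$
The zero curvature equation $\bar\pa P+\pa P^*+[P,P^*]=0$ holds. Its coefficient of $h_j$ is $\pa\bar\pa\log\tau_j-|q_j|^2$, which vanishes by \eqref{tau}. Its coefficient of $f_j$ is $\bar\pa q_j+\frac12q_j\sum_la_{jl}\bar\pa\log\tau_l=0$, and that of $e_j$ is the conjugate.

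Write $z=e^{t+\mathrm i\vartheta}$ and $\mathcal X=\mathcal X_t\,dt+\mathcal X_\vartheta\,d\vartheta$. Solve $d\psi=-\mathcal X\psi$ by Step 1, first along one line $t=t_0$ and then in the $t$ direction. Duhamel's formula shows that $\psi$ is smooth. By zero curvature, $\pa_\vartheta\psi+\mathcal X_\vartheta\psi$ solves the equation in $t$ with zero initial value. So it vanishes, and $d\psi=-\mathcal X\psi$ everywhere.

Since $\Delta\log\tau_j=O(|z|^{\kappa-2})$ and $\kappa<1$, we have $\nabla\log\tau_j=O(|z|^{\kappa-1})$. Thus
\begin{equation}\label{decay}
|\mathcal X_t|+|\mathcal X_\vartheta|=O(e^{\kappa t})\qquad\text{as }t\to-\infty .
\end{equation}
Each solution therefore has a limit as $t\to-\infty$, independent of $\vartheta$. Define $\Psi(z)\in K$ by requiring $\Psi^{-1}x$ to be the solution with limit $x$. Then $d\Psi=\Psi\mathcal X$ on $V^\infty$. The curves $F_j=\tau_j^{1/2}\Psi v_j$ satisfy
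$$\bar\pa F_j=0,\qquad F_j'=\tau_j^{1/2}\Psi\big((\pa\log\tau_j)v_j+q_jf_jv_j\big),$$
and \eqref{curve} follows from \eqref{plucker}. Pairing \eqref{curve} with \eqref{plucker}, we get for all $S\in K$
\begin{equation}\label{wrS}
W\big(\ip{F_i}{Sv_i},\ip{F_i}{Sf_iv_i}\big)=\phi_i\prod_{j\ne i}\ip{F_j}{Sv_j}^{-a_{ij}} .
\end{equation}

\medskip\noindent\emph{Step 3: $\ip{F_j}x\in\cD_R$ for every $x\in V_j^0$.}
For $y=\sum a_\sigma z^\sigma\in\cD_R$ and $r<R$, the quantity
$$\|y\|_r^2:=\sum_\sigma|a_\sigma|^2r^{2\sigma}$$
is the mean of $|y|^2$ over $|z|=r$, $\arg z\in\R$. Since $|a_\sigma|\le r^{-\sigma}\|y\|_r$ and $\Sigma$ has polynomial growth, we have the following compactness property.
\begin{itemize}
\item[(C)] A sequence bounded in $\|\cdot\|_r$ has a subsequence converging to an element of $\cD_r$. For each $r'<r$, both $y$ and $zy'$ converge uniformly on the part of the cover where $|z|\le r'$.
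\end{itemize}

First let $x$ have degree $\gamma$. Put $\psi=\Psi^{-1}x$ and $y=\ip{F_j}x=\tau_j^{1/2}\ip{v_j}\psi$. Let $T$ be multiplication by $e^{2\pi\mathrm i\mu\cdot\gamma'}$ in each degree $\gamma'$. The shift $\vartheta\mapsto\vartheta+2\pi$ changes $\mathcal X$ into $T\mathcal XT^{-1}$, hence $\Psi$ into $T\Psi T^{-1}$. So $z^{-\mu\cdot\gamma}y$ is single-valued and has a Laurent expansion.

For $d<|\gamma|$ we have $\Pi_dx=0$. By \eqref{decay}, along each ray,
$$\|\Pi_d\psi(t)\|\le C_d\int_{-\infty}^te^{\kappa t'}\|\Pi_{d+1}\psi(t')\|\,dt' .$$
Iterating from $d=|\gamma|-1$ down to $d=0$ gives $y=O(|z|^{\kappa|\gamma|})$. Hence all exponents of $y$ lie in $\Sigma$. For general $x$, apply (C) to the functions $\ip{F_j}{\Pi_dx}$, which are bounded by $\tau_j^{1/2}\|x\|$.

\medskip\noindent\emph{Step 4: the set $\mathcal Y$.}
We return to the sequence. Let $\mathcal Y$ consist of all $Y\in(\cD\setminus\{0\})^n$ for which, along some subsequence, one can choose $S\in K$ and constants $C_j\ne0$ such that
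\begin{equation}\label{limit}
y_j:=C_j\ip{F_j}{Sv_j}\to Y_j,\qquad j=1,\dots,n,
\end{equation}
uniformly on the cover of some fixed punctured disc. Here $S$ and $C_j$ vary along the sequence.

Pass to a subsequence and choose $z_0\ne0$ such that $\tau_j(z_0)\to|z_0|^{2c_j}$ for all $j$. The functions $\log\tau_j$ are subharmonic. So they are locally bounded above, and $\limsup\tau_j(z)\le|z|^{2c_j}$ for $z\ne0$. Take $S=\Psi(z_0)$ and $C_j=1$. By (C), the $y_j$ subconverge to series $Y_j\in\cD_R$. These satisfy $|Y_j|\le|z|^{c_j}$, with equality at $z_0$. By the maximum principle, $Y_j$ is a nonzero multiple of $z^{c_j}$. Thus $(z^{c_1},\dots,z^{c_n})\in\mathcal Y$.

\medskip\noindent\emph{Step 5: passing to the limit in the Wronskian.}
Let $Y$ and $y$ be as in \eqref{limit}. Let $\sigma$ be the order of $Y_i$, and put $\delta=\operatorname{dist}(\sigma,\Sigma\setminus\{\sigma\})>0$. Fix $r$ so small that the leading term of $Y_i$ dominates on $|z|=r$. More precisely, far enough along the sequence we may assume that
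$$|y_i|\ge\text{const}>0,\qquad\Big|\frac{zy_i'}{y_i}-\sigma\Big|\le\frac\delta2\qquad\text{for }|z|=r,\ \arg z\in\R .$$
By \eqref{wrS}, there is $x\in\operatorname{span}(v_i,f_iv_i)$ such that $\wt y=\ip{F_i}{Sx}$ solves
$$W(y_i,\wt y)=\mathcal R:=e^{-g_i(0)}\phi_i\prod_{j\ne i}y_j^{-a_{ij}} .$$
By Step 3, $\wt y\in\cD_R$. The coefficient of $z^\sigma$ in $y_i$ is eventually nonzero. After subtracting a multiple of $y_i$, we may therefore assume that $\wt y$ has no term in $z^\sigma$. Then
$$\delta\|\wt y\|_r\le\|z\wt y'-\sigma\wt y\|_r=\Big\|\Big(\frac{zy_i'}{y_i}-\sigma\Big)\wt y+\frac{z\mathcal R}{y_i}\Big\|_r\le\frac\delta2\|\wt y\|_r+C .$$
By (C), $\wt y$ subconverges to a solution $\wt Y\in\cD$ of \eqref{wr}.

Every solution of \eqref{wr} has the form $\wt Y+CY_i$. It is nonzero, and it is the limit of $\wt y+Cy_i=\ip{F_i}{Sx'}$ with $0\ne x'\in\operatorname{span}(v_i,f_iv_i)$. Choose $S_1\in SU(2)_i$ such that $S_1v_i$ is proportional to $x'$. Since $S_1v_j=v_j$ for $j\ne i$, the operators $SS_1$ show that the new tuple belongs to $\mathcal Y$. This proves Proposition \ref{key}.\qed

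\section{Non-integer matrices}\label{nonint}

In this section we prove Theorem \ref{counter}. We place a tower of two bubbles at a point $p$ near the origin. The choice of $\alpha$ makes the forces of the singular source on the two bubbles cancel to leading order. The remaining force is balanced by the boundary.

Put $\theta=1+b$, so that $\mu_1=1+a\theta t/b$ and $\mu_2=1-t$, with $t<\frac14$. With $(d_1,d_2)=(b,a)$, the polynomial $Q$ of \eqref{Q} satisfies
\begin{equation}\label{Qline}
Q(1,c_2)=2a(\theta-c_2)(c_2+t).
\end{equation}
At the first occurrence of the letter $1$ in an admissible word we have $\beta_\ell\ge\alpha_1>2$. So every $m\in\mathcal M$ has $m_1=0$ or $m_1>4\pi$, and $(4\pi,4\pi\theta)\notin\mathcal M$.

We shall use the following theorem of Umehara and Yamada \cite{uy}; see Eremenko \cite[Theorem 1]{ere} for an equivalent form.
\begin{itemize}
\item[(S)] Let $\theta_1,\theta_2,\theta_3>0$ be non-integers. The sphere has a conformal metric of curvature $1$ with three conical points of angles $2\pi\theta_j$ if and only if $\cos\pi\theta_3$ lies strictly between $-\cos\pi(\theta_2-\theta_1)$ and $-\cos\pi(\theta_2+\theta_1)$.
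\end{itemize}

\noindent\emph{Step 1: a fixed point problem.}
Let $\mathbf L=L^2(\R^2,(1+|\xi|)^4d\xi)$ and $\cN\varrho=-\frac1{2\pi}\log|\cdot|*\varrho$. By the Cauchy--Schwarz inequality, for $\varrho$ in a bounded subset of $\mathbf L$ the functions
\begin{equation}\label{newton}
\cN\varrho+\frac1{2\pi}\Big(\int\varrho\Big)\log(1+|\xi|)
\end{equation}
are uniformly bounded, locally equicontinuous, and tend uniformly to $0$ at infinity.

For $0<p\le\frac12$ and small $s>0$, put
$$\delta_2=sp,\qquad\epsilon=e^{-1/\delta_2},\qquad\delta_1=\epsilon\delta_2,\qquad Z(\xi)=\frac\xi{1+|\xi|^2}.$$
The unknowns are $(\varrho_1,\varrho_2,\omega)\in\mathbf L\times\mathbf L\times\R^2$. We write $\rho_j(x)=\delta_j^{-2}\varrho_j(\frac{x-p}{\delta_j})$, $c_j=\frac1{4\pi}\int\varrho_j$, and
$$H_i(x)=\frac1{2\pi}\sum_ja_{ij}\int_{B_1}\log\frac{|1-x\bar y|}{|1-p\bar y|}\,\rho_j(y)\,dy .$$
With $x_j=p+\delta_j\xi$, define $\cT_{p,s}=(\cT_1,\cT_2,\cT_3)$ by
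\begin{align*}
\cT_1(\xi)&=4\,\mathbf 1_{B_1}(x_1)\Big|\frac{x_1}p\Big|^{2\mu_1-2}\exp\Big(2\cN\varrho_1(\xi)-a\cN\varrho_2(\epsilon\xi)+a\cN\varrho_2(0)+H_1(x_1)+\omega\cdot Z(\xi)\Big),\\
\cT_2(\xi)&=4\theta^2\,\mathbf 1_{B_1}(x_2)\Big|\frac{x_2}p\Big|^{-2t}\epsilon^{2bc_1}\exp\Big(2\cN\varrho_2(\xi)-b\cN\varrho_1(\xi/\epsilon)+H_2(x_2)\Big),\\
\cT_3&=\omega-\int Z\varrho_1 .
\end{align*}
At a fixed point the $\rho_j$ are supported in $\overline B_1$, and for some constants $\la_i>0$
\begin{equation}\label{fixed}
\rho_i=\la_i|x|^{2\mu_i-2}\exp\Big(\sum_ja_{ij}\int_{B_1}G(x,y)\rho_j(y)\,dy+\zeta_i\Big).
\end{equation}
Here $G(x,y)=\frac1{2\pi}\log\frac{|1-x\bar y|}{|x-y|}$, $\zeta_1=\omega\cdot Z(\frac{x-p}{\delta_1})$ and $\zeta_2=0$. If $\omega=0$, then $u_i=\log(\rho_i/\la_i)$ solves \eqref{system}--\eqref{dir}.

We work on a small closed ball $\mathcal B$ centred at $(U_1,U_\theta,0)$. There the $\rho_j$ are bounded in $L^1$ and in $L^2(\{|x|>\frac34\})$. So the harmonic functions $H_i$ are bounded on $B_1$ and are $O(|x-p|)$. From \eqref{newton} we obtain
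\begin{equation}\label{Tbound}
\cT_1\le C(1+|\xi|)^{-7/2},\qquad\cT_2\le C|1+s\xi|^{-2t}(1+|\xi|)^{-4}.
\end{equation}
For the first bound, note that $\cT_1\le C(1+\epsilon|\xi|)^C(1+|\xi|)^{-15/4}$. On its support, for $|\xi|\ge1/\epsilon$, we have $(1+\epsilon|\xi|)^C\le(3/\delta_2)^C\le C'\epsilon^{-1/4}\le C'|\xi|^{1/4}$. For the second, note that $2bc_1-4c_2$ is close to $-4-2b$.

The bounds \eqref{Tbound} give uniformly small tails in $\mathbf L$. Together with \eqref{newton}, they show that $\cT_{p,s}$ is continuous and compact, jointly with $s$ in any compact interval of positive values. They also show that, as $s\to0$, it converges uniformly on $\mathcal B$ and in $p$ to the compact $C^1$ map
$$\cT^0=\Big(4e^{2\cN\varrho_1+\omega\cdot Z},\ \ 4\theta^2|\xi|^{2bc_1}e^{2\cN\varrho_2},\ \ \omega-\int Z\varrho_1\Big).$$
If instead $p\to0$ with $s$ fixed, it converges uniformly to $\cT^0$ with its second entry multiplied by $|1+s\xi|^{-2t}$.

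\medskip\noindent\emph{Step 2: a continuum of fixed points.}
Since $\int U_\theta=4\pi\theta$ and $\cN U_\theta=-\log(1+|\xi|^{2\theta})$, and likewise for $U_1$, the centre of $\mathcal B$ is a fixed point of $\cT^0$. We check that it is non-degenerate. A vector $(U_1\psi_1,U_\theta\psi_2,\dot\omega)$ fixed by the differential satisfies
$$\psi_1=2\cN(U_1\psi_1)+\dot\omega\cdot Z,\qquad\int ZU_1\psi_1=0 .$$
Integrate the first equation against $U_1Z$ and use $Z=2\cN(U_1Z)$. This gives $\dot\omega=0$. Proposition \ref{kernel} and the second equation then give $\psi_1=0$. Now $\psi_2=2\cN(U_\theta\psi_2)$, so $\psi_2=0$ by Proposition \ref{kernel}, because $\theta\notin\N$.

Shrink $\mathcal B$ so that its centre is the only fixed point of $\cT^0$, and so that the first and third equations alone force $(\varrho_1,\omega)=(U_1,0)$. For $s\le s_0$, the map $\cT_{p,s}$ has no fixed point on $\pa\mathcal B$, and $\deg(\mathrm{Id}-\cT_{p,s},\mathcal B,0)=\pm1$. Its fixed points tend to the centre as $s\to0$, uniformly in $p$. By the Leray--Schauder continuation theorem, for every $p$ and every $[s_1,s_2]\subset(0,s_0]$ there is a connected set of pairs (parameter, fixed point) whose projection covers $[s_1,s_2]$.

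\medskip\noindent\emph{Step 3: the equation $\omega=0$ is one real equation.}
At a fixed point put $\Gamma=b\int\rho_1\,x\,\pa\zeta_1$, where $\pa$ is the complex derivative. Viewing $\omega$ as a complex number, we have
$$\Gamma=\frac{bp}{\delta_1}\int\varrho_1(1+s\epsilon\xi)\,\pa_\xi(\omega\cdot Z)\,d\xi=\frac{bp}{\delta_1}\Big(\frac{2\pi}3\bar\omega+o(1)|\omega|\Big)\qquad\text{as }s\to0 .$$
So $\Gamma$ is continuous and, after decreasing $s_0$, it vanishes only if $\omega=0$.

On the other hand, $\int_{B_1}x\,\pa\rho_i=-4\pi c_i+\frac12\int_{\pa B_1}\rho_i$, and \eqref{fixed} gives
$$x\,\pa\log\rho_i=\mu_i-1-\frac1{4\pi}\sum_ja_{ij}\int\Big(\frac x{x-y}+\frac{x\bar y}{1-x\bar y}\Big)\rho_j(y)\,dy+x\,\pa\zeta_i .$$
Multiply by $d_i\rho_i$, integrate, sum over $i$, and symmetrize in $x,y$. The result is
\begin{equation}\label{Gamma}
\Gamma=-2\pi Q(c)+\frac12\sum_id_i\int_{\pa B_1}\rho_i+\frac1{4\pi}\sum_{i,j}d_ia_{ij}\iint\re\frac{x\bar y}{1-x\bar y}\,\rho_i(x)\rho_j(y)\,dx\,dy .
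\end{equation}
In particular $\Gamma$ is real. By \eqref{Tbound}, as $sp\to0$ the $\rho_j$ concentrate at $p$ and tend to $0$ uniformly on $\frac34\le|x|\le1$.

\medskip\noindent\emph{Step 4: $\Gamma$ changes sign.}
Fix $p$ and let $s\to0$. Then $c\to(1,\theta)$, where $Q$ vanishes by \eqref{Qline}. At this point $\sum d_ia_{ij}c_ic_j=2\sum d_i\mu_ic_i$. Hence, along any fixed points,
\begin{equation}\label{plus}
\Gamma\to\frac{8\pi p^2}{1-p^2}\,(b\mu_1+a\theta\mu_2)>0 .
\end{equation}

Now decrease $s_0$ so that $|c_2-\theta|\le t/4$ at all fixed points. Fix $s$ and let $p\to0$. By Step 1, any sequence of fixed points has a convergent subsequence. Its limit satisfies $\varrho_1=U_1$ and
$$\varrho_2=4\theta^2|1+s\xi|^{-2t}|\xi|^{2b}e^{2\cN\varrho_2}.$$
Thus $\varrho_2|d\xi|^2$ has curvature $1$, with conical points at $-1/s$, $0$ and $\infty$, and
$$\theta_1=1-t,\qquad\theta_2=\theta,\qquad\theta_3=2c_2-\theta+t\in(\theta,\theta+2t).$$
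The interval $[\theta-2t,\theta+2t]$ contains no integer, so $\cos(\pi\,\cdot)$ is strictly monotone on it. By (S), $\cos\pi\theta_3$ lies strictly between $\cos\pi(\theta+t)$ and $\cos\pi(\theta-t)$. Therefore $\theta_3<\theta+t$, that is, $c_2<\theta$. By \eqref{Qline}, $Q(1,c_2)>0$. The last two terms in \eqref{Gamma} tend to $0$. We conclude that, for fixed $s$ and sufficiently small $p$, we have $\Gamma<0$ at all fixed points.

\medskip\noindent\emph{Step 5: conclusion.}
Given $s_2\le s_0$, choose $p\le s_2$ such that $\Gamma<0$ at all fixed points of $\cT_{p,s_2}$. By \eqref{plus}, choose $s_1<s_2$ such that $\Gamma>0$ at all fixed points of $\cT_{p,s_1}$. On the connected set of Step 2, $\Gamma$ vanishes somewhere. There $\omega=0$, and we have a solution of \eqref{system}--\eqref{dir}.

Finally let $s_2\to0$. Then $p\to0$, $\delta_1\ll\delta_2\ll p$, and $\la_i=\rho_i|_{\pa B_1}\to0$. Moreover $(\varrho_1,\varrho_2)\to(U_1,U_\theta)$ in $\mathbf L\subset L^1$. This is \eqref{bubble}, and it gives the local mass $(4\pi,4\pi\theta)$.\qed

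\appendix
\section{Appendix}

We record the standard non-degeneracy of the bubbles (compare the appendix of \cite{bp}) in the form used above.

\begin{proposition}\label{kernel}
Let $\theta\ge1$, $U_\theta\psi\in\mathbf L$ and $\psi=2\cN(U_\theta\psi)$. If $\theta\notin\N$, then $\psi=0$. If $\theta=1$, then $\psi=\omega\cdot Z$ for some $\omega\in\R^2$.
\end{proposition}

\begin{proof}
The function $\psi$ is continuous and solves $-\Delta\psi=2U_\theta\psi$. By \eqref{newton}, $\psi=C\log|\xi|+o(1)$ at infinity. Its Fourier coefficient of index $\pm N$ is bounded at $r=0$, so it is a multiple of
$$r^N\,\frac{\theta+N-(\theta-N)r^{2\theta}}{1+r^{2\theta}} .$$
If $N\ne\theta$, this is asymptotic to $(N-\theta)r^N$ at infinity. That is incompatible with the behaviour of $\psi$, also for $N=0$. So only $N=\theta$ can occur, and for $\theta=1$ this mode gives the components of $Z$.
\end{proof}

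\end{document}
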